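\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Eventual regularity of anisotropic flat flows]{Eventual regularity of the anisotropic volume-preserving mean curvature flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

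\begin{abstract}
Arya, Jeon and Julin recently proved that a flat flow solution of the volume-preserving mean curvature flow in $\R^2$ or $\R^3$ becomes smooth in finite time, provided that it does not split into several balls. For a smooth elliptic anisotropy the corresponding statement was open even in the plane. We prove it for every smooth elliptic norm, every smooth mobility and every dimension, with exponential convergence to the Wulff shape in each $C^k$-norm. More generally, eventual regularity can fail only if the flow approaches several Wulff shapes and the least distance between them tends to zero. The proof rests on an $\eps$-regularity theorem for the minimizing movements scheme which needs neither a monotonicity formula nor the Li--Yau inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long time behavior of sets $E_t\subset\R^{n+1}$, $n\geq1$, whose outer normal velocity is
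\begin{equation}\label{eq:flow}
V_t=\psi(\nu)\big(\lambda(t)-H\big)\quad\text{on }\pa E_t,\qquad
\lambda(t)=\frac{\int_{\pa E_t}\psi(\nu)H\,d\Ha^n}{\int_{\pa E_t}\psi(\nu)\,d\Ha^n}.
\end{equation}
The surface tension $\phi$ and the mobility $\psi$ are norms which are smooth away from the origin, and $H=\diver\nabla\phi(\nu)$ is the anisotropic mean curvature. We assume that $\phi$ is elliptic, i.e., $\nabla^2\phi(\nu)$ is positive definite on $\nu^\perp$. The flow preserves the volume and decreases $P_\phi(E)=\int_{\pa^*E}\phi(\nu)\,d\Ha^n$. The minimizers of $P_\phi$ with given volume are the translates of the Wulff shapes $W_r=\{\phi^\circ<r\}$, where $\phi^\circ$ is the dual norm. Smooth convex sets converge to a ball in the isotropic case \cite{Hui} and to a Wulff shape in the anisotropic one \cite{And}. General sets develop singularities, and we continue the evolution as a flat flow. This notion goes back to Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS}, and the volume constraint was added by Mugnai-Seis-Spadaro \cite{MSS}. The definition is recalled in Section \ref{sec:flat}.

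In the isotropic case Julin-Niinikoski \cite{JN} showed for $n\leq2$ that a flat flow is asymptotically a union of equal balls. Exponential rates were obtained in \cite{JMPS} for $n=1$ and, when the balls stay apart, in \cite{JMOS} for $n=2$. Building on this, Arya-Jeon-Julin \cite{AJJ} proved for $n\le 2$ that a flat flow which converges to one ball is smooth after a finite time. For smooth elliptic anisotropies in the plane, exponential convergence to a union of Wulff shapes is due to Kim-Kwon \cite{KK}. Kim \cite{Kim} treated planar crystalline flows, including their eventual regularity under a non-bubbling assumption, and pointed out in \cite[Section 1.2]{Kim} that eventual regularity remains open for smooth elliptic $\phi$.

Our main result settles this problem in every dimension.

\begin{theorem}\label{mainthm}
Let $n\geq1$ and let $\{E(t)\}_{t>0}$ be a flat flow solution of \eqref{eq:flow} in $\R^{n+1}$ starting from a bounded set of finite perimeter with volume $|W_r|$. Assume that
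\[
\liminf_{t\to\infty}P_\phi(E(t))<2^{\frac1{n+1}}P_\phi(W_r).
\]
Then there are $T_0,c>0$ and $x_0\in\R^{n+1}$ such that for $t>T_0$ the flow is a smooth classical solution of \eqref{eq:flow} and
\[
\pa E(t)=\{x_0+(r+u(x,t))x:x\in\pa W_1\},\qquad \|u(\cdot,t)\|_{C^k(\pa W_1)}\leq C_ke^{-ct}\quad\text{for all }k\in\N .
\]
\end{theorem}

The assumption holds whenever the initial set has less perimeter than two equal Wulff shapes of the same total volume. Such a pair is stationary, so the constant cannot be improved. Without the assumption we have the following alternative.

\begin{theorem}\label{thm:general}
Let $\{E(t)\}_{t>0}$ be any flat flow solution of \eqref{eq:flow} starting from a bounded set of finite perimeter with volume $|W_r|$. There are $N\in\N$ and unions $F(t)$ of $N$ disjoint translates of $W_R$, where $R=N^{-\frac1{n+1}}r$, such that $|E(t)\Delta F(t)|\to0$ and one of the following holds.
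\begin{itemize}
\item[(a)] After a finite time the flow is a smooth classical solution. It converges exponentially fast in every $C^k$-norm to a union of $N$ translates of $W_R$ with disjoint closures.
\item[(b)] $N\geq2$, and the least distance between two of the shapes in $F(t)$ tends to zero.
\end{itemize}
In both cases, given $s>0$ and $\alpha\in(0,1)$, for all large $t$ the boundary $\pa E(t)$ lies within distance $s$ of $\pa F(t)$, and it is a $C^{2,\alpha}$-hypersurface outside the set of points which are within distance $s$ of two different shapes.
\end{theorem}

In case (b) we make no claim about regularity near the points of contact. The $L^1$-asymptotics in Theorem \ref{thm:general} is only a step towards the regularity statements. We prove it because we need to know that the discrete flows lose no perimeter.

Let us comment on related work. De Gennaro-Stuvard \cite{DS} have shown that flat flows are Brakke flows, but for the isotropic equation without constraint and for $n\leq6$. The anisotropic flows in \cite{ADMS} are constructed by elliptic regularization under a non-fattening assumption. Neither result applies to \eqref{eq:flow}. On the elliptic side, the anisotropic Michael--Simon inequality \cite{FT,DGPR} and Allard's theorem \cite{DFT} are now available, and we use the former.

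\subsection{Outline of the proof}
We take from \cite{AJJ} the idea of running Savin's improvement of flatness \cite{Sav,Wan} directly on the discrete scheme. From the same paper come the sub- and supergraphs, the discrete ABP-estimate and the removal of the Lagrange multiplier, which is only square integrable in time, by an artificial motion. The viscosity approach to Brakke's theorem \cite{Bra} is due to De Philippis-Gasparetto-Schulze \cite{DGS}.

The main obstacle is to keep the multiplicity close to one at all scales. In \cite{AJJ} this is done in $\R^3$ with the Li--Yau inequality, which is tied to the area functional and to the dimension. We instead make the multiplicity a part of the iteration. Minimality gives a local energy inequality (Lemma \ref{lem:energy}), and hence an $L^2$-bound on the curvature at most times. At these times Allard's constancy lemma \cite{All} shows that a flat boundary with mass ratio at most $\frac32$ has mass ratio close to one. The energy inequality carries this to all times and to the next scale (Lemma \ref{lem:mult}). Thus no exceptional times remain.

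We also do without the weak Harnack inequality. The linearized equation has constant coefficients, so the arithmetic-geometric mean inequality gives the ABP-estimate with sharp constant, as in Cabr\'e's proof of the isoperimetric inequality \cite{Cab}. The contact set then has almost full measure (Lemma \ref{lem:ABP}), and this is enough for compactness.

Finally, the iteration has to be started. The Heintze--Karcher argument of Montiel-Ros \cite{MR}, used for flat flows in \cite{JN} and for anisotropic sets in \cite{HLMG,DKS}, needs more than an $L^2$-bound on the curvature in high dimensions. We get the missing information from the scheme, by following the integral of the distance to the boundary in time (Proposition \ref{prop:shape}).

\section{Set-up and statement of the flatness decay}

We write $B_r(x)$ for Euclidean balls, $B_r^n$ for balls in $\R^n$ centered at the origin, and $\omega_n=|B_1^n|$. We set $W=W_1$ and recall that $P_\phi(W_r)=(n+1)|W_r|/r$ and that $H=n/r$ on $\pa W_r$. Integrals over boundaries are taken with respect to $\Ha^n$. The first variation of $P_\phi$ is
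\begin{equation}\label{eq:firstvar}
\int_{\pa^*E}\big(\phi(\nu)\diver X-\nu\cdot DX\,\nabla\phi(\nu)\big)=\int_{\pa^* E}H\,X\cdot\nu .
\end{equation}
The constants $c,C$ depend only on $n,\phi,\psi$ and on the volume and the perimeter of the initial set, unless indicated otherwise.

\subsection{The flat flow solution}\label{sec:flat}
We use the scheme of \cite{MSS}. Let
\[
d_E(x)=\inf_{y\in E}\psi^\circ(x-y)-\inf_{y\notin E}\psi^\circ(x-y).
\]
Fix a bounded set of finite perimeter $E_0$ with $|E_0|=m>0$, and a small $h>0$. Given $E_{k-1}$, let $E_k$ be any minimizer of
\begin{equation}\label{eq:scheme}
F\mapsto P_\phi(F)+\frac1h\int_Fd_{E_{k-1}}\,dx+\frac1{\sqrt h}\big||F|-m\big|.
\end{equation}
The set $E_k$ is bounded, and we identify it with the set of its points of density one. We put $t_k=kh$ and $E^h(t)=E_k$ for $t\in[t_k,t_{k+1})$.

\begin{definition}
A family $\{E(t)\}_{t>0}$ is a \emph{flat flow solution} of \eqref{eq:flow} if, along some sequence $h\to0$, it holds $E^h(t)\to E(t)$ in $L^1$ for every $t>0$.
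\end{definition}

Flat flows exist by the argument in \cite{MSS}. We abbreviate
\[
d_k=d_{E_{k-1}},\qquad V_k=\frac{d_k}{h}\Big|_{\pa E_k},\qquad D_k=E_k\Delta E_{k-1},\qquad \mu_k=\phi(\nu)\,\Ha^n\llcorner\pa^*E_k,
\]
and $\En_k=P_\phi(E_k)+h^{-1/2}||E_k|-m|$. We write $\En^h(t)=\En_k$ for $t\in[t_k,t_{k+1})$. The following estimates are standard \cite{LS,MSS,KK}, and we recall the arguments.

\begin{proposition}\label{prop:apriori}
For $k\geq2$ the following hold.
\begin{itemize}
\item[(i)] $\En_k+\frac1h\int_{D_k}|d_k|\leq\En_{k-1}$. In particular $||E_k|-m|\leq C\sqrt h$ and $c\leq P_\phi(E_k)\leq C$.
\item[(ii)] $|d_k|\leq C\sqrt h$ on $D_k\cup\pa E_k$. If $x\in\pa E_k$ and $s\leq\sqrt h$, then both $E_k$ and its complement occupy a fixed fraction of $B_s(x)$, and $cs^n\leq\mu_k(B_s(x))\leq Cs^n$.
\item[(iii)] The set $\pa^*E_k$ is a $C^2$-hypersurface which is relatively open and has full $\Ha^n$-measure in $\pa E_k$. It contains every point where $\pa E_k$ is touched by a ball from one side. The identity \eqref{eq:firstvar} holds with
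\begin{equation}\label{eq:EL}
H=\lambda_k-V_k,
\end{equation}
where $\lambda_k$ is a constant, $|\lambda_k|\leq h^{-1/2}$, and $|\lambda_k|=h^{-1/2}$ if $|E_k|\neq m$.
\item[(iv)] For a Borel function $g\geq0$ let $g^*(x)=\sup_{B_{C\sqrt h}(x)}g$. Then for all $\ell>0$
\[
h\int_{\pa E_k}gV_k^2\leq\frac Ch\int_{D_k}g^*|d_k|,\qquad \int_{D_k\cap\{|d_k|\leq\ell\}}g\leq C\ell\,\mu_{k-1}(g^*).
\]
\end{itemize}
\end{proposition}

\begin{proof}
For (i) compare $E_k$ with $E_{k-1}$. For (ii) let $x\in\overline{E_k}$ and suppose $\ell=d_k(x)\geq4\sqrt h$. Comparing with $E_k\setminus B_s(x)$ and using the isoperimetric inequality, we find that $\theta(s)=|E_k\cap B_s(x)|$ satisfies $\theta^{\frac n{n+1}}+\ell h^{-1}\theta\leq C\theta'$ for a.e.\ $s<c\ell$. The first term gives $\theta\geq cs^{n+1}$. The second, integrated over $(c\ell/2,c\ell)$, then gives $\ell^2\leq Ch$. The complement is treated in the same way. Hence $P_\phi(E_k)\leq P_\phi(G)+Ch^{-1/2}|G\Delta E_k|$ whenever $G\Delta E_k\subset B_{\sqrt h}(x)$ and $x\in\pa E_k$. The density estimates and the partial regularity follow from the theory of almost minimizers \cite{SSA,DPM}. The equation \eqref{eq:EL} is the Euler-Lagrange equation of \eqref{eq:scheme}, and since $d_k$ is Lipschitz, $\pa^*E_k$ is $C^2$.

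Suppose that a ball touches $\pa E_k$ at $x$. A blow-up at $x$ is a local minimizer $G$ of $P_\phi$ such that $\pa G$ contains the origin and lies on one side of a hyperplane $\Pi\ni0$. By the strong maximum principle \cite{SW}, the support of a $P_\phi$-stationary varifold lying on one side of $\Pi$ either contains $\Pi$ or misses it. Thus $\Pi\subset\pa G$, and $\pa^*G\setminus\Pi$ defines a stationary varifold as well. Its support misses $\Pi\cap\pa^*G$, which is almost all of $\Pi$, and so it misses $\Pi$. Hence $\pa G=\Pi$ near the origin, and $x\in\pa^*E_k$ by the $\eps$-regularity theorem for almost minimizers.

For (iv) let $x\in\pa E_k$ and $\ell=|d_k(x)|>0$. The ball $B=B_{c\ell}(x)$ lies on one side of $\pa E_{k-1}$ and $\ell/2\le|d_k|\le2\ell$ there. So (ii) gives $\int_{\pa E_k\cap B}g\,d_k^2\leq C\int_{D_k\cap B}g^*|d_k|$, and we conclude by Besicovitch's theorem. In the second inequality we may assume $\ell\leq C\sqrt h$. It then follows by covering $\pa E_{k-1}$ with balls of radius $\ell$ and using the lower density bound.
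\end{proof}

We need the anisotropic Michael--Simon inequality of Firester-Tsiamis \cite{FT} in the form given in \cite[Theorem 1.1]{DGPR}. It states that $\mu(\R^{n+1})\leq C\Ha^n(S)^{1/n}|\diver(X\mu)|(\R^{n+1})$, whenever $\mu=\theta\Ha^n\llcorner S$ and the matrix field $X$ takes values in a fixed compact convex set of matrices of rank at least $n$. For convex $\phi$ the matrices in \eqref{eq:firstvar} belong to such a set, see \cite[Section 1.2]{DGPR}. Therefore, for $0\leq\zeta\in C_c^1(\R^{n+1})$,
\begin{equation}\label{eq:MS}
\mu_k(\zeta)\leq C\mu_k(\{\zeta>0\})^{\frac1n}\int_{\pa E_k}\big(\zeta|H|+|\nabla\zeta|\big).
\end{equation}
The effect of the volume constraint will be measured by
\begin{equation}\label{def:f}
f_k=1+|\lambda_k|+\frac{|D_k|}h .
\end{equation}
By Proposition \ref{prop:apriori} it holds $hf_k^2\leq C$.

\subsection{Flatness decay}
Fix a multiple $t_*\geq1$ of $h$ and a point $x_*\in\pa E^h(t_*)$. We translate $(x_*,t_*)$ to the origin, shift the index $k$ accordingly, and choose any orthonormal coordinates $x=(y,x_{n+1})$. We write $e=e_{n+1}$, $C_{r,\bar r}=B_r^n\times(-\bar r,\bar r)$ and $C_r=C_{r,r}$. For the subgraph of a function $u$ the equation \eqref{eq:flow} reads
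\begin{equation}\label{eq:graph}
\pa_tu=M(\nabla u)\big(\lambda+\ba(\nabla u):\nabla^2u\big),\qquad M(p)=\psi(-p,1),\quad \ba(p)=\big(\pa_{ij}\phi(-p,1)\big)_{i,j\leq n}.
\end{equation}
Define $\Lambda$ by $\Lambda(0)=0$ and $\Lambda(t_k)-\Lambda(t_{k-1})=h\lambda_k$. For $c\in\R$, $p\in\R^n$ and a symmetric matrix $A$ we set $b=\nabla M(p)$ and
\begin{equation}\label{def:Q}
Q_{c,p,A}(y,t)=c+p\cdot y+\tfrac12A\big(y+\Lambda(t)b\big)\cdot\big(y+\Lambda(t)b\big)+tM(p)\,\ba(p):A+M(p)\Lambda(t).
\end{equation}
The last term is the vertical motion from \cite{AJJ}. The horizontal shift $\Lambda b$ is needed because the mobility is anisotropic.

We say that the flow is \emph{$\delta$-flat at scale $r$} with respect to $Q$ if for all $t_k\in(-r^2,0]$
\begin{equation}\label{def:flat}
\begin{gathered}
\{x_{n+1}<Q(y,t_k)-\delta r\}\subset E_k\subset\{x_{n+1}\leq Q(y,t_k)+\delta r\}\quad\text{in }C_{r,\bar r},\\
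\mu_k(C_{r,\bar r})\leq\tfrac32\,\phi(e)\,\omega_nr^n .
\end{gathered}
\end{equation}
The height $\bar r\geq r$ stays fixed. The next theorem is proved in Section \ref{sec:decay}.

\begin{theorem}\label{thm:decay}
Let $\alpha\in(0,1)$. There are $\sigma\in(0,\frac14)$ and $C_0,r_0,\eps>0$ with the following property. Assume that the flow is $\delta$-flat at scale $r\leq r_0$ with respect to $Q_{c,p,A}$ and that
\begin{equation}\label{eq:small}
\delta\leq\eps,\qquad|p|\leq\eps,\qquad r^2|A|^2\leq\eps\delta,\qquad\sqrt h\leq\eps\delta r,\qquad\sum_{-r^2<t_k\leq0}hf_k^2\leq\eps^2 .
\end{equation}
Then the flow is $\sigma^{1+\alpha}\delta$-flat at scale $\sigma r$ with respect to some $Q_{c',p',A'}$ such that
\[
r^{-1}|c'-c|+|p'-p|+r|A'-A|\leq C_0\delta .
\]
\end{theorem}

\subsection{The sub- and supergraphs}\label{sec:graphs}
In the proof of Theorem \ref{thm:decay} we rescale so that $r=1$. This replaces $h,\lambda_k,f_k$ by $h/r^2,r\lambda_k,rf_k$. It preserves the form of \eqref{def:Q}, the conditions \eqref{eq:small} and the local estimates in Proposition \ref{prop:apriori}. Then $|\Lambda|\leq\eps$ and $|A|\le\eps$, and $|c|\leq\delta$ since $0\in\pa E^h(0)$. So $Q_k=Q_{c,p,A}(\cdot,t_k)$ satisfies $|Q_k|\leq C\eps$ in $B_1^n$. Following \cite{AJJ} we define
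\[
u_k^-(y)=\min\{s:(y,s)\in\pa E_k\cap C_1\},\qquad u_k^+(y)=\max\{s:(y,s)\in\pa E_k\cap C_1\},
\]
and
\[
v_k^\pm=\frac{u_k^\pm-Q_k}\delta .
\]
Then $-1\leq v_k^-\leq v_k^+\leq1$, and the functions $v_k^-$ and $-v_k^+$ are lower semicontinuous. The points of $C_1$ below the graph of $u_k^-$ belong to $E_k$, and those above the graph of $u_k^+$ do not. We write $v^\pm(y,t)=v_k^\pm(y)$ for $t\in[t_k,t_{k+1})$, and
\[
\Omega=B^n_{3/4}\times(-\tfrac34,0],\qquad \ba_0=M(0)\,\ba(0),\qquad Lv=\ba_0:\nabla^2v .
\]

\section{Preliminary results}

This section contains the estimates which come from the variational structure. We work in the original coordinates and with $k\geq2$.

\subsection{The Lagrange multipliers}

\begin{lemma}\label{lem:lambda}
For all small $\eta>0$ it holds
\begin{equation}\label{eq:lambda}
|\lambda_k|\leq C(1+\|V_k\|_{L^1}),\qquad\big|(n+1)\lambda_k|E_k|-nP_\phi(E_k)\big|\leq C\eta^{\frac1n}+\frac C\eta\|V_k\|_{L^1}.
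\end{equation}
Moreover, for $h\leq s<t$,
\begin{equation}\label{eq:diss}
\begin{gathered}
\sum_{s<t_k\leq t}\Big(h\|V_k\|_{L^2}^2+\frac{|D_k|^2}h\Big)\leq C\big(\En^h(s)-\En^h(t)\big),\\
\sum_{s<t_k\leq t}hf_k^2\leq C\big(t-s+h+\En^h(s)-\En^h(t)\big).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Divide $\R^{n+1}$ into unit cubes. Call a cube $K$ heavy if $\mu_k(3K)\geq\eta$ or $|E_k\cap K|\geq\eta$, and light otherwise. There are at most $C/\eta$ heavy cubes. Hence there is a smooth field $\xi(x)=(\xi_1(x_1),\dots,\xi_{n+1}(x_{n+1}))$ with $0\leq\xi_i'\leq1$ and $|\xi|\leq C/\eta$ such that $D\xi=I$ on the heavy cubes. By the relative isoperimetric inequality, $|E_k\cap K|\leq C\eta^{1/n}\mu_k(K)$ for every light cube. Therefore
\begin{equation}\label{eq:xi}
\int_{E_k}\diver\xi=(n+1)|E_k|+O(\eta^{\frac1n}).
\end{equation}
By \eqref{eq:firstvar} and \eqref{eq:EL},
\[
\lambda_k\int_{E_k}\diver\xi=\int_{\pa E_k}\big(\phi(\nu)\diver\xi-\nu\cdot D\xi\,\nabla\phi(\nu)\big)+\int_{\pa E_k}V_k\,\xi\cdot\nu .
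\]
A fixed small $\eta$ gives the first inequality in \eqref{eq:lambda}. For the second, note that the first integrand on the right equals $n\phi(\nu)$ on the heavy cubes. By \eqref{eq:MS} the light cubes have total $\mu_k$-measure at most $C\eta^{1/n}\int_{\pa E_k}(1+|H|)\leq C\eta^{1/n}(1+\|V_k\|_{L^1})$.

Proposition \ref{prop:apriori} (iv) gives $|D_k|\leq C\ell+\ell^{-1}\int_{D_k}|d_k|$ for all $\ell>0$, that is, $|D_k|^2\leq C\int_{D_k}|d_k|$. Now \eqref{eq:diss} follows from Proposition \ref{prop:apriori} (i), (iv) and \eqref{eq:lambda}.
\end{proof}

\subsection{The local energy inequality}

\begin{lemma}\label{lem:energy}
There is $r_1>0$ such that the following holds. Let $\chi$ be a smooth function supported in a ball of radius $r_1$, with $0\leq\chi\leq1$ and $|\nabla\chi|\leq\beta\leq h^{-1/2}$. Let $U$ be the $C\sqrt h$-neighborhood of its support. Then
\begin{equation}\label{eq:energy}
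\mu_k(\chi^3)+\frac1{2h}\int_{D_k}\chi^3|d_k|\leq(1+Chf_k^2)\,\mu_{k-1}(\chi^3)+Ch\beta^2\mu_{k-1}(U).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1:} Let $\mathcal F(G)=P_\phi(G)+\frac1h\int_Gd_k-\lambda_k|G|$. We claim that
\begin{equation}\label{eq:quasi}
\mathcal F(E_k)\leq\mathcal F(G)+\frac Ch\big(|G|-|E_k|\big)^2\qquad\text{if }G\Delta E_k\subset B_{r_1}(x_0).
\end{equation}
Take the field $\xi$ in \eqref{eq:xi} with a fixed small $\eta$, and multiply it by a cut-off function which vanishes in $B_{2r_1}(x_0)$ and equals one outside $B_{3r_1}(x_0)$. This changes $\int_{E_k}\diver\xi$ by at most $Cr_1^n$, so for a small fixed $r_1$ the integral is still at least $m/2$. Let $\Phi_s=\mathrm{id}+s\xi$. The function $s\mapsto\mathcal F(\Phi_s(E_k))$ has zero derivative at $s=0$ by \eqref{eq:EL}. Its derivative is Lipschitz with constant $C/h$, because $|\lambda_k|\le h^{-1/2}$, $d_k$ is Lipschitz and
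\[
\frac d{ds}\int_{\Phi_s(E_k)}d_k=\int_{\pa E_k}d_k(\Phi_s)\,\xi\cdot(\operatorname{cof}D\Phi_s)\nu .
\]
If $|G\Delta E_k|$ is smaller than a fixed constant, we may choose $s$ with $|s|\leq C||G|-|E_k||$ and $|\Phi_s(G)|=|E_k|$. Minimality then gives
\[
\mathcal F(E_k)\leq\mathcal F(\Phi_s(G))=\mathcal F(G)+\mathcal F(\Phi_s(E_k))-\mathcal F(E_k)\leq\mathcal F(G)+Cs^2/h .
\]
Decreasing $r_1$, while keeping the field $\xi$ fixed, we obtain \eqref{eq:quasi}.

\textbf{Step 2:} Let $\zeta=\chi^3$. We apply \eqref{eq:quasi} to the set which equals $E_{k-1}$ in $\{\zeta>s\}$ and $E_k$ elsewhere. By \eqref{def:f} we get, for a.e.\ $s>0$,
\begin{multline*}
\mu_k(\{\zeta>s\})+\frac1h\int_{D_k\cap\{\zeta>s\}}|d_k|\\
\leq\mu_{k-1}(\{\zeta>s\})+C\Ha^n(D_k\cap\{\zeta=s\})+Cf_k|D_k\cap\{\zeta>s\}|.
\end{multline*}
Integration in $s$ yields
\[
\mu_k(\zeta)+\frac1h\int_{D_k}\zeta|d_k|\leq\mu_{k-1}(\zeta)+C\int_{D_k}\big(\beta\chi^2+f_k\zeta\big).
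\]
Let $K$ be a large constant. On $\{2^{-i-1}<\chi\leq2^{-i}\}$ the term with $\beta\chi^2$ is absorbed by the left-hand side wherever $|d_k|>Kh\beta2^i$. By Proposition \ref{prop:apriori} (iv) the remaining part is at most $Ch\beta^22^{-i}\mu_{k-1}(U)$, which is summable over $i\geq0$. Likewise the term with $f_k\zeta$ is absorbed wherever $|d_k|>Khf_k$, and the remaining part is at most $Chf_k^2\mu_{k-1}(\zeta^*)$. Finally, $\zeta^*\leq C\zeta+C(\beta\sqrt h)^31_U$, $hf_k^2\leq C$ and $\beta\sqrt h\leq1$. This proves \eqref{eq:energy}.
\end{proof}

Apart from the size of the support, the lemma is invariant under the rescaling in Section \ref{sec:graphs}. Its first consequence is a discrete version of Brakke's clearing-out lemma \cite{Bra}.

\begin{lemma}\label{lem:clearing}
Given $r\leq r_1$ and $K\geq1$, there is $\delta>0$ such that the following holds for small $h$. Assume that $\sum hf_k^2\leq K$, the sum being over $t_k\in[t-r^2,t]$, and that $\mu_k(B_r(x))\leq\delta$ for these $k$. Then $\pa E^h(t)\cap B_{r/4}(x)=\emptyset$.
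\end{lemma}

\begin{proof}
The constants in this proof depend on $r$ and $K$. Let $B^i$ be the ball around $x$ with radius $r(\frac12+2^{-i-1})$, let $I^i=[t-r^2(\frac12+2^{-i-1}),t]$, and set $\gamma_i=4^{-2ni}\delta$. We claim that $\mu_k(B^i)\leq\gamma_i$ for all $t_k\in I^i$, up to and including the first $i$ with $\gamma_i<ch^{n/2}$. The lemma then follows from the lower density bound.

Assume the claim for an index $i$ with $\gamma_i\geq ch^{n/2}$. Then $2^{-i}\geq ch^{1/8}$, so Lemma \ref{lem:energy} applies to cut-off functions between $B^{i+1}$ and $B^i$, with $\beta=C2^i$. Let $B'$ be the ball halfway between the two. Summing \eqref{eq:energy}, and using Proposition \ref{prop:apriori} (iv) and \eqref{eq:EL}, we get
\[
\sum h\int_{\pa E_k\cap B'}H^2\leq C4^i\gamma_i,
\]
where the sum runs over all steps in $I^i$ but the first. Let $\tau=\gamma_i^{1/n}$, so that $h\ll\tau\ll2^{-i}r^2$. Given $t_k\in I^{i+1}$, there is $t_l\in[t_k-\tau,t_k]$ with $\int_{\pa E_l\cap B'}H^2\leq C4^i\gamma_i/\tau$. Let $\chi$ be a cut-off function between $B^{i+1}$ and $B'$. By \eqref{eq:MS} it holds $\mu_l(\chi^3)\leq C2^i\gamma_i^{1+1/n}\tau^{-1/2}$. Using \eqref{eq:energy} from step $l$ to step $k$ we obtain
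\[
\mu_k(B^{i+1})\leq C\big(\mu_l(\chi^3)+4^i\tau\gamma_i\big)\leq C4^i\gamma_i^{1+\frac1{2n}}=C\delta^{\frac1{2n}}\gamma_i\leq\gamma_{i+1}
\]
when $\delta$ is small.
\end{proof}

\subsection{The asymptotic shape}
Fix a flat flow. By Helly's theorem we may assume that $\En^h(t)$ converges for every $t$ to a non-increasing function $\En(t)$. We set $\En_\infty=\lim_{t\to\infty}\En(t)>0$.

\begin{proposition}\label{prop:shape}
There are $N\in\N$ and $R>0$ with $N|W_R|=m$ and $\En_\infty=NP_\phi(W_R)$. Moreover, there are unions $F(t)$ of $N$ disjoint translates of $W_R$ such that $|E(t)\Delta F(t)|\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} Let $\rho_k$ be the signed $\phi^\circ$-distance to $\pa E_k$, taken positive in $E_k$. Since $|E_k|\le C$, it holds $\rho_k\leq C$. For $x\in E_k$ let $\pi(x)\in\pa E_k$ be a nearest point, chosen in a measurable way. By Proposition \ref{prop:apriori} (iii) it is a regular point, and $x=\pi(x)-\rho_k(x)\nabla\phi(\nu)$. For $z\in\pa^*E_k$ let $\tau(z)$ be the supremum of those $s\geq0$ for which $\rho_k(z-s\nabla\phi(\nu(z)))=s$. For $s<\tau(z)$ the map $(z,s)\mapsto z-s\nabla\phi(\nu(z))$ has Jacobian $\phi(\nu)\prod_i(1-s\kappa_i)$. Here the $\kappa_i$ are the anisotropic principal curvatures, their sum is $H$, and every factor is non-negative. As in \cite{MR,HLMG}, the area formula and the arithmetic-geometric mean inequality give, for $g\geq0$,
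\begin{equation}\label{eq:HK}
\int_{E_k}g(\pi(x),\rho_k(x))\,dx\leq\int\int_0^{\tau(z)}g(z,s)\Big(1-\frac{sH(z)}n\Big)_+^n\,ds\,d\mu_k(z).
\end{equation}

We claim that for every time interval $I\subset[1,\infty)$
\begin{equation}\label{eq:foot}
\sum_{t_k\in I}h\int_{E_k}|V_k\circ\pi|\,dx\leq C+C\sum_{t_k\in I}h\|V_k\|_{L^1}.
\end{equation}
The function $\rho_{k-1}$ is $1$-Lipschitz with respect to $\phi^\circ$, and it is comparable to $-d_k$. Hence, for $x\in E_k$,
\[
\rho_k(x)-\rho_{k-1}(x)\geq-\rho_{k-1}(\pi(x))\geq h\big(cV_k^+-CV_k^-\big)(\pi(x)),
\]
where $V_k^\pm$ are the positive and negative parts. On the other hand,
\[
\int_{E_k}(\rho_k-\rho_{k-1})=\int_{E_k}\rho_k-\int_{E_{k-1}}\rho_{k-1}+\int_{D_k}|\rho_{k-1}|,
\]
and the sum of these quantities over $t_k\in I$ is bounded, by Proposition \ref{prop:apriori} (i). So \eqref{eq:foot} follows once we show that $\int_{E_k}V_k^-\circ\pi\leq C\|V_k\|_{L^1}$. If $\lambda_k\geq0$, then $H>0$ wherever $V_k<0$, and this is immediate from \eqref{eq:HK}. If $\lambda_k<0$, then $\|V_k\|_{L^1}\geq c$ by \eqref{eq:lambda}. In this case $V_k^-\leq H^++|\lambda_k|$, and \eqref{eq:HK} gives $\int_{E_k}H^+\circ\pi\leq P_\phi(E_k)$. Thus $\int_{E_k}V_k^-\circ\pi\leq C(1+|\lambda_k|)\leq C\|V_k\|_{L^1}$.

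\textbf{Step 2:} Let $s_j\to\infty$ be any sequence. Choose $T_j\to\infty$ so slowly that $T_j(\En(s_j)-\En_\infty)\to0$. Then choose $h_j$ so small that $|E^{h_j}(s_j)\Delta E(s_j)|\to0$ and $T_j|\En^{h_j}(t)-\En_\infty|\to0$ uniformly for $t\in[s_j,s_j+T_j]$. By \eqref{eq:diss} and \eqref{eq:foot} there is a step in this interval such that the corresponding set, which we call $G_j$, satisfies
\[
\|V\|_{L^2(\pa G_j)}+\int_{G_j}|V\circ\pi|\,dx\to0,\qquad|G_j\Delta E(s_j)|\to0 .
\]
From now on the index $j$ refers to $G_j$. By \eqref{eq:lambda} the multipliers are bounded, so $|G_j|=m$ and $P_\phi(G_j)\to\En_\infty$. Again by \eqref{eq:lambda}, they converge to $n/R$, where
\[
R=(n+1)m/\En_\infty .
\]

Let $\Gamma_j=\{z\in\pa^*G_j:|H-n/R|\leq\delta_j\}$, where $\delta_j\to0$ sufficiently slowly. Then $\pi(x)\in\Gamma_j$ for all $x\in G_j$ outside a set of volume $o(1)$. Hence \eqref{eq:HK} gives
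\[
m\leq\int_{\Gamma_j}\int_0^{\tau(z)}\Big(1-\frac sR\Big)_+^nds\,d\mu_j+o(1)\leq\frac{\En_\infty R}{n+1}+o(1)=m+o(1).
\]
It follows, after increasing $\delta_j\to0$ if necessary, that $\tau>R-\delta_j$ on $\Gamma_j$ outside a set of $\mu_j$-measure $o(1)$. By \eqref{eq:HK} once more, all of $G_j$ but a volume $o(1)$ lies within $\phi^\circ$-distance $R$ of the set $S_j=\{\rho_j\geq R-\delta_j\}$. Similarly, for $0<a<R$ and $N:=m/|W_R|$,
\begin{equation}\label{eq:core}
|\{\rho_j>R-a\}|\leq\En_\infty\int_{R-a}^R\Big(1-\frac sR\Big)^nds+o(1)=N|W_a|+o(1).
\end{equation}

Suppose that, along a subsequence, $S_j$ contains $N'$ points whose mutual $\phi^\circ$-distances are at least $2a$. The translates of $W_{a-\delta_j}$ centered at these points are disjoint and lie in $\{\rho_j>R-a\}$, so $N'\leq N$ by \eqref{eq:core}. Take the largest $N'$ for which this happens with some $a>0$, and call the points $x_j^1,\dots,x_j^{N'}$. By maximality $S_j$ lies within distance $o(1)$ of these points. Therefore $G_j$ differs from $\bigcup_i(x_j^i+W_R)$ by a volume $o(1)$. This gives $m\leq N'|W_R|$. Hence $N'=N$, and the overlaps have volume $o(1)$. After moving the centers by $o(1)$ the shapes are disjoint. Finally $\En_\infty=(n+1)m/R=NP_\phi(W_R)$. Since $N$ and $R$ do not depend on the sequence $s_j$, the claim follows.
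\end{proof}

\section{The ABP-estimate}

In this section we assume \eqref{def:flat} and \eqref{eq:small} with $r=1$, and we use the notation of Section \ref{sec:graphs}. We state the results for $v^-$. Since the norms are even, they hold for $-v^+$ with the same proofs. The first lemma shows that a small perturbation of $v^-$ is a discrete supersolution of $\pa_t-L$.

\begin{lemma}\label{lem:visco}
For every $K\geq1$ there is $C_K$ such that the following holds when $\eps$ is small enough, depending on $K$. Define
\[
w_k=v_k^-+C_K\sum_{-1<t_i\leq t_k}h(|\lambda_i|+\eps),
\]
so that $0\le w_k-v_k^-\leq3C_K\eps$. Let $y\in B^n_{3/4}$ and $t_k\in(-\frac78,0]$, and let $g_0,g_1$ be $C^2$-functions whose first and second derivatives are bounded by $K$. Assume that $g_0\leq w_{k-1}$ within distance $C\sqrt h$ of $y$ and that $w_k-g_1$ has a local minimum at $y$. Then $w_k$ is $C^2$ near $y$ and
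\begin{equation}\label{eq:visco}
\frac{w_k(y)-g_0(y)}h\geq(1-C_K\eps)\,Lw_k(y).
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u_k^-$ and $v=v_k^-$. The boundary is touched at $x=(y,u(y))$ by a ball contained in $E_k$, so $x$ is a regular point. Since $u$ is trapped near $y$ between the touching function and the local sheet of the boundary, it parametrizes this sheet. Hence $u$ is $C^2$ near $y$, and $|\nabla v(y)|\leq K$, $\nabla^2v(y)\geq-KI$. By \eqref{eq:EL},
\begin{equation}\label{eq:ELgraph}
\frac{d_k(x)}h=\lambda_k+\ba(\nabla u(y)):\big(A+\delta\nabla^2v(y)\big).
\end{equation}

Let $\tilde g_0=g_0-(w_{k-1}-v_{k-1}^-)$, which differs from $g_0$ by a constant, and let $g=Q_{k-1}+\delta\tilde g_0$. Within distance $C\sqrt h$ of $x$ the subgraph of $g$ is contained in $E_{k-1}$, and $|\nabla^2g|\leq1$. We claim that $d=d_k(x)$ satisfies
\begin{equation}\label{eq:dist}
M(\nabla g(y))\,d\leq u(y)-g(y)+Cd^2 .
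\end{equation}
Let $\mathbf n=(-\nabla g(y),1)$, so that $\psi(\mathbf n)=M(\nabla g(y))$. By Taylor's formula, if $|z|\leq C\sqrt h$ and $x+z\notin E_{k-1}$, then $u(y)-g(y)+z\cdot\mathbf n\geq-C|z|^2$. If $d>0$, we may take $z=-s\nabla\psi(\mathbf n)$ for any $0<s<d$, and then $z\cdot\mathbf n=-s\psi(\mathbf n)$. If $d\leq0$, there is such a $z$ with $\psi^\circ(z)=|d|$, and then $z\cdot\mathbf n\leq|d|\psi(\mathbf n)$. In both cases we get \eqref{eq:dist}.

Since $|d|\leq C\sqrt h\leq C\eps\delta$, we may write \eqref{eq:dist} as $\tilde Md\leq u(y)-g(y)$, where $|\tilde M-M(\nabla g(y))|\leq C\eps\delta$. Together with \eqref{eq:ELgraph} this gives, at the point $y$,
\begin{equation}\label{eq:combined}
\tilde M\lambda_k+\tilde M\ba(\nabla u):A+\delta\,\tilde M\ba(\nabla u):\nabla^2v\leq\frac{Q_k-Q_{k-1}}h+\delta\,\frac{v-\tilde g_0}h .
\end{equation}
From \eqref{def:Q} we compute
\[
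\frac{Q_k-Q_{k-1}}h=M(p)\,\ba(p):A+\lambda_k\Big(M(p)+b\cdot A\big(y+\Lambda(t_{k-1})b\big)+\tfrac12h\lambda_kAb\cdot b\Big).
\]
We have $\nabla Q_{k-1}=p+A(y+\Lambda(t_{k-1})b)$, $|A|^2\leq\eps\delta$ and $h|\lambda_k|\leq\sqrt h\leq\eps\delta$. So the large bracket equals $M(\nabla Q_{k-1})+O(\eps\delta)=\tilde M+O(K\delta)$. Moreover,
\[
\tilde M\ba(\nabla u)=M(p)\,\ba(p)+O(|A|+K\delta)=\ba_0+O(K\eps).
\]
Hence the terms containing $A$ in \eqref{eq:combined} cancel up to $O(K\eps\delta)$, and those containing $\lambda_k$ cancel up to $O(K\delta|\lambda_k|)$. Since $\nabla^2v+KI\geq0$, it also holds $\tilde M\ba(\nabla u):\nabla^2v\geq(1-CK\eps)Lv-CK^2\eps$. Dividing \eqref{eq:combined} by $\delta$ we conclude
\[
\frac{v(y)-\tilde g_0(y)}h\geq(1-CK\eps)Lv(y)-CK^2(|\lambda_k|+\eps).
\]
As $Lv(y)\geq-CK$, we obtain \eqref{eq:visco} for a suitable choice of the constants. Indeed, we first fix the factor $1-C'_K\eps$ with $C_K'=CK$. Replacing $C_K'$ by a larger $C_K$ costs at most $CK\,C_K\eps$, and this is paid for by taking the coefficient of the sum in the definition of $w_k$ larger still. We denote both constants by $C_K$, since only their dependence on $K$ matters below.
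\end{proof}

For $\Theta\geq1$ let $\A^-(\Theta)$ be the set of $(y,t)\in\Omega$, with $t\in[t_k,t_{k+1})$, such that
\begin{equation}\label{def:contact}
v_i^-(y')\geq v_k^-(y)-C\Theta\big(|y'-y|+t_k-t_i\big)\qquad\text{for all }y'\in B^n_{3/4},\ -\tfrac34<t_i\leq t_k .
\end{equation}
We define $\A^+(\Theta)$ in the same way, with $-v^+$ in place of $v^-$.

\begin{lemma}\label{lem:ABP}
If $\Theta$ is large and $\eps$ is small depending on $\Theta$, then
\[
|\Omega\setminus\A^\pm(\Theta)|\leq C\Theta^{-1/2}+C_\Theta\eps .
\]
\end{lemma}

\begin{proof}
Let $q(y)=\frac12\ba_0^{-1}y\cdot y$, and let $w_k$ be as in Lemma \ref{lem:visco} with $K=C\Theta$. We may assume that $|w_k|\leq2$. For $\xi$ in the ball $B'\subset\R^n$ of radius $\frac34-C\Theta^{-1/2}$ set
\[
z_k(\xi)=\min_{|y|\leq7/8}\big(w_k(y)+\Theta q(y-\xi)\big)-\Theta t_k .
\]
Every minimizer $y$ lies in $B^n_{3/4}$. We apply Lemma \ref{lem:visco} with $g_1=-\Theta q(\cdot-\xi)$ and $g_0=g_1+z_{k-1}(\xi)+\Theta t_{k-1}$. With the notation $s_k(y)=Lw_k(y)/\Theta$ it gives
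\begin{equation}\label{eq:timejac}
z_{k-1}(\xi)-z_k(\xi)\leq\Theta h\big(1-(1-C_\Theta\eps)s_k(y)\big).
\end{equation}
Moreover $\xi=\Psi_k(y):=y+\Theta^{-1}\ba_0\nabla w_k(y)$. The matrix $D\Psi_k(y)$ has non-negative eigenvalues and trace $n+s_k(y)$. Therefore $s_k(y)\geq-n$ and
\begin{equation}\label{eq:spacejac}
0\leq\det D\Psi_k(y)\leq\Big(1+\frac{s_k(y)}n\Big)^n .
\end{equation}

Let $k_1$ be the last index with $t_{k_1}\leq-\frac34$, and let $z_k^*=\min_{k_1\leq i\leq k}z_i$. Denote by $A_k$ the set of minimizers $y$ at step $k$ which belong to some $\xi\in B'$ with $z_k^*(\xi)<z_{k-1}^*(\xi)$. For such $\xi$ it holds $z_k(\xi)\le z_i(\xi)$ for $k_1\le i\leq k$. Since $w_i-v_i^-$ increases with $i$, this implies \eqref{def:contact} for every $y\in A_k$. It also holds $z_{k-1}^*(\xi)-z_k^*(\xi)\leq z_{k-1}(\xi)-z_k(\xi)$. Now $(1-s)(1+s/n)^n\leq(1-s)e^s\leq1$ for $-n\leq s\leq1$, and so
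\[
\big(1-(1-C_\Theta\eps)s\big)_+\Big(1+\frac sn\Big)^n\leq1+C'_\Theta\eps\qquad\text{for all }s\geq-n .
\]
By \eqref{eq:timejac}, \eqref{eq:spacejac} and the area formula we deduce
\[
\int_{B'}(z_{k-1}^*-z_k^*)\,d\xi\leq(1+C'_\Theta\eps)\,\Theta h|A_k| .
\]
We sum over $k_1<k\leq0$ and use $z^*_{k_1}-z_0^*\geq z_{k_1}-z_0\geq\frac34\Theta-4$. This yields
\[
(1+C'_\Theta\eps)\sum_kh|A_k|\geq\Big(\frac34-\frac4\Theta\Big)|B'|\geq|\Omega|-C\Theta^{-1/2}.
\]
Since $h\leq\eps$, the claim follows.
\end{proof}

\section{Flatness decay}\label{sec:decay}

We fix $r_0=r_1/2$. In this section we consider a sequence of discrete flows, rescaled to $r=1$, which satisfy \eqref{def:flat} and \eqref{eq:small} with $\eps=\eps_j\to0$. In particular $h\to0$, and the boundaries in $C_1$ converge uniformly to the plane $\{x_{n+1}=0\}$. We omit the index $j$ when no confusion can arise. The rotated copies of $\phi$ and $\psi$ form a compact family, so we may assume that they converge smoothly, and we suppress this in the notation too.

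\subsection{Improvement of the multiplicity}
We use Allard's strong constancy lemma \cite{All}, see also \cite[Lemma 4.3]{DDG}. It concerns a bounded sequence of non-negative functions $N_j$ in $L^1(B)$, where $B\subset\R^n$ is a ball. If $\nabla N_j=\diver X_j+Y_j$ for measures with $|X_j|(B)\to0$ and $\sup_j|Y_j|(B)<\infty$, then a subsequence converges in $L^1_{loc}(B)$.

\begin{lemma}\label{lem:mult}
As $j\to\infty$ it holds $|\{v^-<v^+\}\cap\Omega|\to0$. Moreover, for every $\sigma\in(0,\frac12)$,
\[
\limsup_{j\to\infty}\max_{-1/2<t_k\leq0}\mu_k(C_\sigma)\leq\phi(e)\,\omega_n\sigma^n .
\]
\end{lemma}

\begin{proof}
Fix $s<1$ with $s^n>\frac34$. We sum \eqref{eq:energy} for a cut-off function between $C_s$ and $C_1$. By the mass bound in \eqref{def:flat}, Proposition \ref{prop:apriori} (iv) and \eqref{eq:EL},
\begin{equation}\label{eq:H2}
\sum_{-7/8<t_k\leq0}h\int_{\pa E_k\cap C_s}H^2\leq C .
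\end{equation}

\textbf{Step 1:} Let $k=k_j$ be any steps for which $\int_{\pa E_k\cap C_s}H^2$ stays bounded. Let $N_j(y)$ be the number of points of $\pa E_k\cap C_1$ above $y$. We claim that
\begin{equation}\label{eq:goodtime}
N_j\to1\quad\text{in }L^1_{loc}(B_s^n),\qquad \mu_k\rightharpoonup\phi(e)\,\Ha^n\llcorner\{x_{n+1}=0\}\quad\text{in }C_s .
\end{equation}
Let $\chi\in C_c^1(B_s^n)$. The vector fields below are cut off in the vertical direction away from the boundary, which has no effect. Using $X=\chi^2x_{n+1}\nabla\phi(e)$ in \eqref{eq:firstvar} we get
\[
\int_{\pa E_k\cap C_1}\chi^2\Big(\phi(\nu)\phi(e)-\big(\nu\cdot\nabla\phi(e)\big)\big(e\cdot\nabla\phi(\nu)\big)\Big)\leq C_\chi\int_{\pa E_k\cap C_s}|x_{n+1}|(1+|H|)\to0 .
\]
Write $\nu=(\nu',\nu_{n+1})$. It holds $|e\cdot\nabla\phi(\nu)|\leq\phi(e)$, and by ellipticity $|\nu\cdot\nabla\phi(e)|\leq\phi(\nu)-c|\nu'|^2$. Hence $\int|\nu'|^2\to0$ locally in $C_s$.

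Next we use $X=\chi e_i$, $i\leq n$, in \eqref{eq:firstvar}. We have $|\phi(\nu)-\phi(e)|\nu_{n+1}||\leq C|\nu'|$, and $\int\chi|\nu_{n+1}|=\int\chi N_j\,dy$ by the area formula. Thus
\[
\Big|\int N_j\,\pa_i\chi\,dy\Big|\leq C\int_{\pa E_k\cap C_s}|\nu'|\big(|\nabla\chi|+|\chi||H|\big).
\]
By the Cauchy-Schwarz inequality the constancy lemma applies in every smaller ball, with $|Y_j|\to0$. So a subsequence of $N_j$ converges in $L^1_{loc}(B_s^n)$ to a constant $\theta$, which is a positive integer. The measures $\mu_k$ converge to $\theta\phi(e)\Ha^n\llcorner\{x_{n+1}=0\}$. The mass bound gives $\theta s^n\leq\frac32$, and therefore $\theta=1$. This proves \eqref{eq:goodtime}.

\textbf{Step 2:} By \eqref{eq:H2}, the steps with $\int_{\pa E_k\cap C_s}H^2>K$ take up a time at most $C/K$. At the other steps \eqref{eq:goodtime} holds uniformly, since the sequence $k_j$ was arbitrary. As $N_j(y)=1$ implies $v_k^-(y)=v_k^+(y)$, the first claim follows by letting $K\to\infty$.

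Let $t_k\in(-\frac12,0]$ and $\tau\in(0,\frac14)$. By \eqref{eq:H2} there is $t_l\in[t_k-\tau,t_k]$ with $\int_{\pa E_l\cap C_s}H^2\leq C/\tau$. Let $\chi$ be a cut-off function in $C_s$ which equals one on $C_\sigma$. By \eqref{eq:energy} and \eqref{eq:goodtime},
\[
\mu_k(C_\sigma)\leq(1+o(1))\mu_l(\chi^3)+C_\chi\tau\leq\phi(e)\int\chi^3(y,0)\,dy+C_\chi\tau+o(1).
\]
We let $j\to\infty$, then $\tau\to0$, and finally shrink the support of $\chi$.
\end{proof}

\subsection{Proof of the flatness decay}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:decay}}]
By interior estimates there is $C_1$ with the following property. Every solution of $\pa_tv=Lv$ in $\Omega$ with $|v|\leq1$ has a Taylor polynomial
\[
P(y,t)=\tilde c+\tilde p\cdot y+\tfrac12\tilde Ay\cdot y+t\,\ba_0:\tilde A,\qquad|\tilde c|+|\tilde p|+|\tilde A|\leq C_1,
\]
such that $|v-P|\leq C_1\sigma^3$ in $B^n_\sigma\times(-\sigma^2,0]$ for all $\sigma\le\frac14$. We set $C_0=C_1$ and fix $\sigma$ with $C_1\sigma^3\leq\frac12\sigma^{2+\alpha}$. Assume that the theorem fails for every $\eps>0$, and take a sequence of counterexamples as above. After passing to a subsequence, $v_j^-$ and $-v_j^+$ $\Gamma$-converge in $\Omega$ to functions $\underline v$ and $-\overline v$, where $-1\leq\underline v\leq\overline v\leq1$.

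\textbf{Step 1:} The function $\underline v$ is a viscosity supersolution of $\pa_tv=Lv$ in $\Omega$, the final time included. Indeed, let $g$ be smooth and let $\underline v-g$ have a strict local minimum at a point of $\Omega$. Since $w_k-v_k^-\to0$ uniformly, the function $(y,k)\mapsto w_k(y)-g(y,t_k)$ has local minima converging to this point. At such a minimum we use Lemma \ref{lem:visco} with $g_1=g(\cdot,t_k)$ and $g_0=g(\cdot,t_{k-1})+w_k(y)-g(y,t_k)$, and obtain
\[
\frac{g(y,t_k)-g(y,t_{k-1})}h\geq(1-C_g\eps)\,Lg(y,t_k).
\]
In the limit $\pa_tg\geq Lg$. In the same way $\overline v$ is a subsolution.

\textbf{Step 2:} We show that $\underline v=\overline v$. Fix a large $\Theta$, and let $Z$ be the set of points which belong to $\A^-(\Theta)\cap\A^+(\Theta)\cap\{v^-=v^+\}$ for infinitely many $j$. By Lemmas \ref{lem:ABP} and \ref{lem:mult} it holds $|\Omega\setminus Z|\leq C\Theta^{-1/2}$. If $(y,t)\in Z$, then \eqref{def:contact} and the $\Gamma$-convergence give
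\[
0\leq\overline v(y',t')-\underline v(y',t')\leq C\Theta\big(|y'-y|+t-t'\big)\qquad\text{for all }(y',t')\in\Omega\text{ with }t'<t .
\]
So $\overline v-\underline v$ vanishes at each of its Lebesgue points in $Z$. Letting $\Theta\to\infty$ we get $\overline v=\underline v$ almost everywhere. After a linear change of variables $L$ is the Laplacian, and sub- and supersolutions satisfy the mean value inequalities on heat balls. Hence $\overline v=\underline v=:v$ everywhere for $t<0$. Thus $v$ is a bounded solution, and it extends smoothly to $t=0$. To include the final time, fix $y_0\in B^n_{3/4}$ and a large $K$. We compare $\overline v$ and $\underline v$ with $v\pm K(|y-y_0|^2+C(t+\tau))$ near $y_0$ for $t\in[-\tau,0]$, and let $\tau\to0$. This gives $\overline v(y_0,0)=\underline v(y_0,0)=v(y_0,0)$. We conclude that $v_j^\pm\to v$ locally uniformly in $\Omega$.

\textbf{Step 3:} Let $P$ be the Taylor polynomial of $v$ and set $(c',p',A')=(c,p,A)+\delta(\tilde c,\tilde p,\tilde A)$. Since $|p|,|A|,|\Lambda|,\delta\leq\eps$, it follows from \eqref{def:Q} that
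\[
|Q_{c',p',A'}-Q_{c,p,A}-\delta P|\leq C\eps\delta\qquad\text{in }\Omega .
\]
Therefore, for large $j$, it holds $|u_k^\pm-Q_{c',p',A'}(\cdot,t_k)|\leq\sigma^{2+\alpha}\delta$ in $B_\sigma^n$ for all $t_k\in(-\sigma^2,0]$. This is the first condition in \eqref{def:flat} at scale $\sigma$. The second holds for large $j$ by Lemma \ref{lem:mult}. We have reached a contradiction.
\end{proof}

\section{Final regularity estimate and the proof of the main theorems}

\subsection{Final regularity estimate}
We return to a fixed flat flow. By \eqref{eq:diss} we may assume that the piecewise constant multipliers converge weakly in $L^2_{loc}(1,\infty)$ to a function $\lambda$.

\begin{proposition}\label{prop:reg}
For $\alpha\in(0,1)$ there are $\delta_0,\kappa>0$ with the following property. Fix orthonormal coordinates, $r\leq r_0$ and $t_*\geq2$. Assume that for all small $h$ it holds $\sum hf_k^2\leq\delta_0^2$, the sum being over $t_k\in[t_*-2r^2,t_*]$, and that for these $k$
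\[
\{x_{n+1}<-\delta_0r\}\subset E_k\subset\{x_{n+1}\leq\delta_0r\}\quad\text{in }C_r,\qquad\mu_k(C_r)\leq\tfrac54\,\phi(e)\,\omega_nr^n .
\]
Then for $t\in(t_*-\kappa r^2,t_*]$ the set $E(t)\cap C_{\kappa r,r}$ is the subgraph of a function $u(\cdot,t)$ with $\|u(\cdot,t)\|_{C^{2,\alpha}}\leq C(r,\alpha)$. The function $u$ is absolutely continuous and $\frac12$-H\"older continuous in time, with a constant $C(r,\alpha)$, and it solves \eqref{eq:graph} for almost every $t$.
\end{proposition}

\begin{proof}
Choose $\kappa$ with $\frac54\leq\frac32(1-\kappa)^n$, and let $\delta_0\le\kappa$. Let $u_h^\pm$ be the sub- and supergraphs in $C_r$. Take a time $t_k\in(t_*-\kappa r^2-h,t_*]$ and a point of $\pa E_k\cap C_{\kappa r,r}$ as the origin. Since $|\Lambda|\leq\delta_0r$, the flow is $\bar\delta$-flat at scale $\bar r=(1-\kappa)r$ with respect to $Q_{0,0,0}$, where $\bar\delta=C\delta_0$.

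We iterate Theorem \ref{thm:decay} with the scales $s_i=\sigma^i\bar r$ and with $\delta_i=\sigma^{i(1+\alpha)}\bar\delta$. The parameters obtained satisfy $|p_i|+\bar r|A_i|\leq C\bar\delta$. Hence, if $\delta_0$ is small, it holds $|p_i|\leq\eps$ and $s_i^2|A_i|^2\leq C\bar\delta^2\sigma^{2i}\leq\eps\delta_i$. So the iteration continues as long as $\sqrt h\leq\eps\delta_is_i$. For each $i$ and all small $h$, uniformly in the base point, we obtain
\[
|u_h^\pm-Q_{c_i,p_i,A_i}|\leq\delta_is_i\qquad\text{for }|y|<s_i,\ -s_i^2<t_k\leq0 .
\]
Thus $u_h^+-u_h^-\to0$, and these functions are asymptotically equicontinuous. They converge uniformly to a function $u$ whose subgraph is $E(t)$.

We pass to the limit in the parameters, first as $h\to0$ and then as $i\to\infty$. For every base point $(\bar y,\bar t)$, taken as the origin, we find bounded $p$ and $A$ such that
\[
|u(y,t)-u(0,0)-Q_{0,p,A}(y,t)|\leq C(|y|^2+|t|)^{1+\frac\alpha2}\qquad\text{for }t\leq0,
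\]
where now $\Lambda(t)=\int_0^t\lambda$. Taking $t=0$ shows that $u(\cdot,\bar t)\in C^{2,\alpha}$, with $p=\nabla u(\bar y,\bar t)$ and $A=\nabla^2u(\bar y,\bar t)$. Taking $y=0$ gives
\[
u(0,t)-u(0,0)=tM(p)\,\ba(p):A+M(p)\Lambda(t)+O\big(\Lambda(t)^2+|t|^{1+\frac\alpha2}\big).
\]
Since $\Lambda(t)^2\leq|t|\int_t^0\lambda^2$, the time increments of $u$ are bounded by $C\int(1+|\lambda|)$. Moreover, \eqref{eq:graph} holds for the left derivative at every Lebesgue point of $\lambda$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:general}}]
Let $N,R$ and $F(t)$ be as in Proposition \ref{prop:shape}.

\textbf{Step 1:} We prove the last statement of the theorem. Fix $\delta>0$, let $t_*$ be large and write $F=F(t_*)$. For small $h$ we have $\En^h(t_*-2)-\En^h(t_*)\leq\delta$. By \eqref{eq:diss} and Proposition \ref{prop:shape} we may also assume that for all $t_k\in[t_*-1,t_*]$
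\[
|E_k\Delta F|\leq\delta,\qquad P_\phi(E_k)\leq NP_\phi(W_R)+\delta=P_\phi(F)+\delta .
\]
The last equality holds because disjoint Wulff shapes touch at finitely many points. We apply the lower semicontinuity of $P_\phi$ separately to each group of shapes which stay at bounded distance from each other. Since the total masses converge, it shows that for every fixed $s'>0$, as $\delta\to0$,
\begin{equation}\label{eq:mass}
\mu_k(\{\dist(\cdot,\pa F)>s'/2\})\leq o(1),\qquad\mu_k(Z)\leq P_\phi(F;Z+B_{s'})+o(1),
\end{equation}
uniformly over $F$ and over all cylinders $Z$. By Lemma \ref{lem:clearing} and \eqref{eq:diss}, for small $\delta$ the boundary $\pa E_k$ lies within distance $s'$ of $\pa F$ for all $t_k\in[t_*-\frac12,t_*]$. By the $L^1$-closeness, $E_k$ then agrees with $F$ outside a $Cs'$-neighborhood of $\pa F$, except possibly near the points of contact.

Now fix $s>0$. Let $z\in\pa F$ have distance at least $s/2$ from the other shapes, and take coordinates at $z$ with $e$ the outer normal. We choose first $r$ small depending on $s$, then $s'\ll\delta_0r$, and then $\delta$. In $C_r$ the surface $\pa F$ is within $Cr^2$ of its tangent plane, and $\sum hf_k^2\leq C(r^2+\delta)$ by \eqref{eq:diss}. Together with \eqref{eq:mass}, this gives the assumptions of Proposition \ref{prop:reg}. The cylinders $C_{\kappa r}$ so obtained cover the part of $\pa E(t_*)$ which is not within distance $s$ of two shapes. This proves the statement.

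\textbf{Step 2:} Let $\gamma(t)$ be the least distance between two shapes of $F(t)$, with $\gamma=\infty$ if $N=1$. Assume that (b) fails. Then there is $s>0$ such that $\gamma(t)\geq6s$ for arbitrarily large $t$.

Let $t_*$ be any large time with $\gamma(t_*)\geq3s$. Step 1 applies to the whole boundary. So on $(t_*-\kappa r^2,t_*]$ the flow is locally given by graphs as in Proposition \ref{prop:reg}, with uniform bounds. By interpolation $\nabla^2u$ is H\"older continuous in space and time. Since $|E(t)|=m$ for all $t$, it holds $\int_{\pa E(t)}\psi(\nu)(\lambda-H)=0$ for a.e.\ $t$. Thus $\lambda$ is given by the formula in \eqref{eq:flow} and is H\"older continuous, and the solution is classical. As $\lambda$ does not depend on $y$, we may differentiate \eqref{eq:graph} in space, and the Schauder estimates bound all spatial derivatives. The equation and the formula for $\lambda$ then bound the time derivatives. By interpolation, $\pa E(t_*)$ consists of $N$ radial graphs over the shapes of $F(t_*)$, whose $C^k$-norms tend to zero as $t_*\to\infty$.

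\textbf{Step 3:} Set $\D(t)=P_\phi(E(t))-NP_\phi(W_R)$ and $\omega(t)=\|H-\lambda\|_{L^2(\pa E(t))}$. We claim that at all large times with $\gamma(t)\geq3s$
\begin{equation}\label{eq:loj}
|\D(t)|\leq C\omega(t)^2 .
\end{equation}
Let $G$ be a component of $E(t)$, rescaled so that $|G|=|W|$. The rescaled $\lambda$ is then close to $n$. Let $\D_G=P_\phi(G)-P_\phi(W)$. By the quantitative Wulff inequality \cite{FMP} we may translate $G$ so that $|G\Delta W|^2\leq C\D_G$. Then $\pa G=\{(1+g(x))x:x\in\pa W\}$ with $g$ small in $C^2$ and $\|g\|_{L^1}^2\leq C\D_G$.

The functional $J(g)=P_\phi(G)-n|G|$ has a critical point at $g=0$, and by ellipticity $J''(0)[g,g]\geq c\|\nabla g\|_{L^2}^2-C\|g\|_{L^2}^2$. By Taylor's formula, both $2\D_G=2(J(g)-J(0))$ and $J'(g)[g]$ equal $J''(0)[g,g]$ up to an error $O(\|g\|_{C^1}\|g\|_{H^1}^2)$. Since $\|g\|_{L^2}\leq\eta\|\nabla g\|_{L^2}+C_\eta\|g\|_{L^1}$ for all $\eta>0$, we first obtain $\|g\|_{H^1}^2\leq C\D_G$. Next,
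\[
J'(g)[g]=\int_{\pa W}(H-n)\,g(1+g)^n\,\phi(\nu_W),
\]
and the volume constraint gives $\int_{\pa W}g(1+g)^n\phi(\nu_W)=O(\|g\|_{L^2}^2)$. Hence
\[
2\D_G\leq C\omega\|g\|_{L^2}+C\big(|\lambda-n|+\|g\|_{C^1}\big)\|g\|_{H^1}^2,
\]
and therefore $0\leq\D_G\leq C\omega^2$.

We scale back and let $|W_{R_i}|$ be the volume of the $i$-th component $G_i$. Using $X=x-x_i$ in \eqref{eq:firstvar}, with $x_i\in G_i$, we get $nP_\phi(G_i)=(n+1)\lambda|G_i|+O(\omega)$. Consequently $n/R_i=\lambda+O(\omega)$. Since $\sum_iR_i^{n+1}=NR^{n+1}$, it follows that $|R_i-R|\leq C\omega$ and $|\sum_iR_i^n-NR^n|\leq C\omega^2$. This proves \eqref{eq:loj}.

\textbf{Step 4:} On a late time interval $[t_1,t_2]$ where $\gamma\geq3s$ it holds
\[
\D'=-\int_{\pa E(t)}\psi(\nu)(H-\lambda)^2\leq-c\,\omega^2 .
\]
By \eqref{eq:loj}, the function $\operatorname{sgn}(\D)|\D|^{1/2}$ decreases at a rate at least $c\,\omega$. Therefore
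\begin{equation}\label{eq:length}
|E(t_2)\Delta E(t_1)|\leq C\int_{t_1}^{t_2}\omega\,dt\leq C\big(|\D(t_1)|^{\frac12}+|\D(t_2)|^{\frac12}\big),
\end{equation}
and the right-hand side tends to zero as $t_1\to\infty$, by Step 2. There is $\eta>0$ such that, for large times, $\gamma(t_1)\geq6s$ and $|E(t)\Delta E(t_1)|\leq\eta$ imply $\gamma(t)\geq3s$. Choose a large $t_1$ with $\gamma(t_1)\geq6s$. The flow is continuous in $L^1$ by \eqref{eq:diss}, so \eqref{eq:length} shows that $|E(t)\Delta E(t_1)|$ never reaches $\eta$. Hence $\gamma\geq3s$ and the flow is smooth on $[t_1,\infty)$.

Now $\D$ decreases to zero, and $\D'\leq-c\D$ by \eqref{eq:loj}. By \eqref{eq:length}, $E(t)$ converges exponentially fast in $L^1$. The limit is a union of $N$ translates of $W_R$ at distance at least $3s$ from each other. Interpolating with the uniform bounds from Step 2, we obtain exponential convergence in every $C^k$-norm, at a rate independent of $k$. Thus (a) holds.
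\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mainthm}}]
Since $|E(t)\Delta F(t)|\to0$, lower semicontinuity gives, as in Step 1 above,
\[
\liminf_{t\to\infty}P_\phi(E(t))\geq NP_\phi(W_R)=N^{\frac1{n+1}}P_\phi(W_r).
\]
The assumption forces $N=1$, and so alternative (a) of Theorem \ref{thm:general} holds.
\end{proof}

\end{document}
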